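\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Bin}{\mathrm{Bin}}

\title{Coded trace reconstruction is worst-case trace reconstruction\\ at logarithmic length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many traces of a deletion channel are needed to decode a code of rate $1-\eps$? We show that, for binary codes, the answer is the worst-case trace complexity of strings of length $\Theta(L)$, where $L=\log(1/\eps)$ and the worst case is measured at exponentially small error. Our upper and lower bounds differ only by constant factors in this length and in the number of traces. They hold for every fixed deletion probability and every block length $n\ge1/\eps$, and the codes are encodable and decodable in polynomial time. Together with recent worst-case results, this lowers the number of traces from $\exp(\tilde O(L^{1/5}))$ to $\exp(O((\log L)^3(\log\log L)^6))$. The same characterization holds for random strings, with $L=\log n$. It extends to alphabets of size $Q\le1/\eps$, and shows that $O(L)$ traces suffice exactly when $Q\ge\eps^{-\Omega(1)}$.
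\end{abstract}

\section{Introduction}

A \emph{trace} of a string is what remains after each symbol is deleted independently with probability $q$. The \emph{trace reconstruction} problem \cite{BKKM} is to recover the string from independent traces. In the \emph{worst case} the string is arbitrary, and in the \emph{average case} it is uniformly random. In the \emph{coded} problem \cite{CGMR}, which models DNA storage, it belongs to a high rate code of our choosing.

\begin{question}
How many traces does the best code of rate $1-\eps$ and length $n$ over an alphabet of size $Q$ need?
\end{question}

Write $L=\log(1/\eps)$. Brakensiek, Li and Spang \cite{BLS} showed that $\exp(O(L^{1/3}))$ traces suffice for binary codes, however large $n$ is, by reducing the coded problem to the average case. We reduce both problems to the worst case.

\paragraph{Contributions.} Throughout, $q\in(0,1)$ is fixed and known.
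\begin{enumerate}
\item \textbf{Matching bounds.} We characterize the optimal number of traces by the worst-case problem at length $\Theta(L/\log Q)$ (Theorems~\ref{thm:ub} and~\ref{thm:lb}).
\item \textbf{Fewer traces.} For binary codes, a number of traces quasipolynomial in $L$ suffices (Corollary~\ref{cor:binary}).
\item \textbf{All lengths, efficiently.} The codes exist down to one redundant symbol. They are encoded and decoded in time polynomial in $n$, uniformly in $\eps$ and $Q$.
\item \textbf{Average case.} We give a black-box reduction from the average case to the ordinary worst case (Theorem~\ref{thm:avg}).
\item \textbf{Alphabet size.} We find the alphabet size needed for $O(L)$ traces, answering a question in \cite{BLS} (Corollary~\ref{cor:alphabet}).
\end{enumerate}

\subsection{Related work}

\paragraph{Worst-case trace reconstruction.}
For length $m$, the upper bound $\exp(O(m^{1/3}))$ of \cite{DOS,NP} was improved to $\exp(\tilde O(m^{1/5}))$ by Chase \cite{Chase}, and to $\exp(\log^{O(1)}m)$ by Burudgunte, Valiant and Wang \cite{BVW}. Two preprints of OpenAI give the current upper bound $\exp(O(\log^3m\,(\log\log m)^6))$ \cite{OAIu} and the lower bound $m^{\Omega(\log\log m)}$ \cite{OAIl}.

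\paragraph{Average-case trace reconstruction.}
Following \cite{HMPW,PZ}, Holden, Pemantle, Peres and Zhai \cite{HPPZ} reached $\exp(O(\log^{1/3}n))$ traces. The best previous bound, and the work closest to ours, is Rubinstein's $\exp(\tilde O(\log^{1/5}n))$ \cite{Rub}. He reduces the average case to a \emph{shifted} worst-case problem, in which the traces are only approximately aligned. That problem is at least as hard as the ordinary one, so a new worst-case bound does not pass through his reduction as a black box. Lower bounds were already known to transfer from the worst case to the average case \cite{MPV,HL}.

\paragraph{Coded trace reconstruction.}
Inserting Rubinstein's bound into the reduction of \cite{BLS} gives $\exp(\tilde O(L^{1/5}))$ traces, the best bound we know of before this work. The encoder of \cite{BLS} runs in polynomial time when $\eps=\Omega(\log\log n/\log n)$. That paper also transfers average-case lower bounds to codes. It further shows that $\Omega(L)$ traces are needed over any alphabet, and that $O(L)$ suffice over an alphabet of size $2^{O(L/\eps)}$.

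\subsection{Main results}

Let $\Sigma=\{0,\dots,Q-1\}$, and let $P_x$ be the law of a trace of $x$. A code $\mathcal C\subseteq\Sigma^n$ has \emph{rate} $\log|\mathcal C|/(n\log Q)$. It is \emph{$(T,q,\delta)$ trace reconstructible} if some decoder recovers each $x\in\mathcal C$ from $T$ traces with error probability at most $\delta$. We measure the worst case by its hardest pair.

\begin{definition}
Let $h^2(\mu,\nu)=1-\sum_y\sqrt{\mu(y)\nu(y)}$ be the squared Hellinger distance, and set
\[
D(m)=\max_{a\ne a'\in\{0,1\}^m}\frac1{h^2(P_a,P_{a'})}.
\]
For real $t>0$, put $D(t)=D(\lceil t\rceil)$.
\end{definition}

Recovering every $m$-bit string with error $3^{-m}$ takes $\Theta(mD(m))$ traces (Lemma~\ref{lem:wc}). In the next two theorems $c,C,\eps_0>0$ depend only on $q$, and
\[
\eps\le\eps_0,\qquad 2\le Q\le1/\eps,\qquad n\ge1/\eps .
\]
All statements about running time assume that $q$ is rational.

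\begin{theorem}[Upper bound]\label{thm:ub}
There is a code $\mathcal C\subseteq\Sigma^n$ of rate at least $1-\eps$ that is $(T,q,\eps2^{-\eps^{13}n})$ trace reconstructible with
\[
T\le CL\cdot D(CL/\log Q).
\]
It can be constructed, encoded and decoded deterministically in time $n^{C}$.
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lb}
Let $T\le cL\cdot D(cL/\log Q)$. For every code $\mathcal C\subseteq\Sigma^n$ of rate at least $1-\eps$, every decoder recovers a uniformly random codeword from $T$ traces with probability at most $\exp(-\eps^{2/3}n)$.
\end{theorem}

The upper bound rests on the following result.

\begin{theorem}[Average case]\label{thm:avg}
For every $A\ge1$ there is $C=C(q,A)$ such that, for large $n$ and $2\le Q\le n$, a uniformly random string in $\Sigma^n$ can be recovered in polynomial time, with probability at least $1-n^{-A}$, from $C\log n\cdot D(C\log n/\log Q)$ traces. With a small constant $c(q)$ in place of $C$, no algorithm succeeds with probability above $\exp(-n^{1/3})$.
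\end{theorem}

Substituting the known bounds on $D$ (Theorem~\ref{thm:known}) gives two corollaries.

\begin{corollary}\label{cor:binary}
For binary codes of rate $1-\eps$ and any length $n\ge1/\eps$, the optimal number $T$ of traces for error $1/3$ satisfies
\[
L^{\Omega(\log\log L)}\le T\le\exp\!\big(O((\log L)^3(\log\log L)^6)\big).
\]
The same bounds hold for random $n$-bit strings with $L=\log n$.
\end{corollary}

\begin{corollary}\label{cor:alphabet}
For $Q\le1/\eps$, rate $1-\eps$ is achievable with $O(L)$ traces if and only if $\log Q=\Omega(L)$.
\end{corollary}

\begin{remark}
The new part of Corollary~\ref{cor:binary} is the upper bound. For large $n$, its lower bound also follows by combining \cite{OAIl,HL,BLS}. We do not close the gap between the two. Our theorems show that it is exactly the gap in the worst-case problem.
\end{remark}

\begin{remark}
The proofs of the three theorems use the 2026 preprints only once, to absorb a polynomial using \cite{OAIl}. Without that step, the upper bounds hold with $D(m)+m^{O(1)}$ in place of $D(m)$.
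\end{remark}

\subsection{Techniques}

As in \cite{PZ,HPPZ,Rub}, we decode from left to right, using known substrings as anchors. A worst-case theorem concerns a string with sharp ends, so we must produce both ends of a short piece of $x$.

\paragraph{The left end.}
One cannot tell exactly where a given position of $x$ falls in a trace. However, one can \emph{sample} a cut so that the pair (trace, cut) has almost exactly the law of the pair (trace, true cut). We draw a random embedding of the anchor into the trace. It almost always meets the true embedding on both sides of the anchor's midpoint, and then the two can be exchanged. Such path switching is a classical device \cite{KM}. Here it yields ordinary traces of the suffix, with no shift.

\paragraph{The right end.}
The decoder knows no anchor to the right, but only the analysis needs one. Suppose two typical windows have nearly the same trace law. By the generating function method of Chen, De, Lee, Servedio and Sinha \cite{CDLSS} (see also \cite{MS}), they have the same short substrings. We deduce that they share an anchor. Cutting there gives two distinct short strings with nearly the same trace law, contrary to the definition of $D$. The cutting error is additive, so we lose only a constant factor against $D$.

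\paragraph{Codes and the lower bound.}
We encode into typical strings by enumerative coding \cite{Cover}, guided by a pessimistic estimator \cite{Rag}. Long codes use buffers and synchronization strings, following \cite{CGMR,BLS}. The lower bound reveals block boundaries to the decoder, as in \cite{MPV,HL,BLS}.

\subsection{Paper organization}
Section~\ref{sec:prelim} collects standard tools. Section~\ref{sec:cut} develops the cut rule. Sections~\ref{sec:avg} and~\ref{sec:codes} prove the upper bounds for random strings and for codes. Section~\ref{sec:lb} proves the lower bounds.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basics}

Put $p=1-q$. Logarithms are base 2, and constants depend only on $q$ unless stated otherwise. We write $x_I$ for the restriction of $x$ to an interval $I$, and $x(i,j]=x_{i+1}\cdots x_j$.

The distance $h$ is a metric, and it does not increase under randomized maps. The quantity $1-h^2$ is multiplicative over product laws. Moreover
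\[
h^2\le\TV\le\sqrt2\,h,\qquad \sum_y\min(\mu(y),\nu(y))\ge\tfrac12\big(1-h^2(\mu,\nu)\big)^2 .
\]
We use a robust test in the style of Le Cam and Birg\'e, with the statistic of Suresh \cite{Sur}.

\begin{lemma}\label{lem:test}
Let $\psi=(\nu-\nu')/(\nu+\nu')$, with $\psi=0$ where both laws vanish. If $h^2(\nu,\nu')\ge\eta$ and $\TV(\mu,\nu)\le\eta/4$, then $\E_\mu e^{-\psi/9}\le e^{-\eta/36}$.
\end{lemma}
\begin{proof}
Let $\Delta=\sum(\nu-\nu')^2/(\nu+\nu')$, which lies between $2h^2$ and $4h^2$. We have $\E_\nu\psi=\Delta/2$ and $\E_\nu\psi^2\le\Delta$. Since $|\psi|\le1$ and $\TV(\mu,\nu)\le\Delta/8$, it follows that $\E_\mu\psi\ge\Delta/4$ and $\E_\mu\psi^2\le9\Delta/8$. Now $e^{-t}\le1-t+t^2$ for $|t|\le1$, so $\E_\mu e^{-\psi/9}\le1-\Delta/72$.
\end{proof}

\subsection{Worst-case trace reconstruction}

\begin{lemma}\label{lem:wc}
\begin{enumerate}
\item[(a)] $D$ is nondecreasing and $D(1)=1/p$.
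\item[(b)] Distinct strings $a,a'$ of length at most $m$, over any alphabet, satisfy
\[h^2(P_a,P_{a'})\ge\min\{1/D(m),\,p^2/(2m^2)\}.\]
\item[(c)] Some $a\ne a'\in\{0,1\}^m$ satisfy $\sum_y\min(P_a^{\otimes T}(y),P_{a'}^{\otimes T}(y))\ge\frac12q^{2T/(pD(m))}$ for all $T$.
\item[(d)] Recovering every $m$-bit string with error $1/3$ takes between $D(m)/18$ and $O(mD(m))$ traces. With error $3^{-m}$ and $m\ge2$, it takes $\Theta(mD(m))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Appending $0$ to both strings acts on traces as a randomized map. Also $h^2(P_0,P_1)=p$.

(b) If the lengths are equal, map the alphabet to $\{0,1\}$ so that the strings remain distinct. Otherwise the mean trace lengths differ by at least $p$, so $\TV\ge p/m$.

(c) Take the hardest pair, and use $1-t\ge q^{t/p}$ for $0\le t\le p$.

(d) Error $1/3$ forces the $T$-fold laws of the hardest pair to have $\TV\ge1/3$, so $1/18\le T/D(m)$. The other lower bound follows from (c). For the upper bounds, apply Lemma~\ref{lem:test}, Markov's inequality and a union bound over the $2^m$ alternatives.
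\end{proof}

By part (d), the cited bounds on worst-case trace complexity take the following form.

\begin{theorem}\label{thm:known}
For fixed $q\in(0,1)$ and large $m$:
\begin{enumerate}
\item[(a)] $D(m)\le\exp(O(m^{1/3}))$ \textup{\cite{DOS,NP}};
\item[(b)] $D(m)\le\exp(O(\log^3m\,(\log\log m)^6))$ \textup{\cite{OAIu}};
\item[(c)] $D(m)\ge m^{\Omega(\log\log m)}$ \textup{\cite{OAIl}}.
\end{enumerate}
\end{theorem}

\subsection{Synchronization strings and outer codes}

The next statement is the case $\eta=1/3$ of \cite[Theorem 5.10]{HS17}, with the construction of \cite{HS18}.

\begin{theorem}\label{thm:sync}
There is an absolute constant $R$ such that, for every $n_1$, one can construct in polynomial time a string $z\in[R]^{n_1}$ with the following property. Given a string obtained from $z$ by at most $d$ insertions and deletions, a polynomial time algorithm assigns each received symbol an index in $[n_1]\cup\{\perp\}$. All but $3d$ of the non-inserted symbols receive their original index.
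\end{theorem}

We also need a standard outer code, described in Appendix~\ref{app}.

\begin{lemma}\label{lem:outer}
Let $\eps$ be small, $g\ge\eps^{-2}/2$ and $n_1\ge\eps^{-3}$. There is a code of length $n_1$ over $\{0,1\}^g$, of rate at least $1-\eps/2$, that corrects $\eps^4n_1$ substitutions. It can be constructed, encoded and decoded in time $\mathrm{poly}(n_1,g)$.
\end{lemma}

\section{Sampling an exact cut}\label{sec:cut}

\subsection{Informative strings}

Let $Z(u,y)=Q^{|y|}P_u(y)$. Call $u$ \emph{$s$-informative} if
\[
\Pr_{Y\sim P_u}[Z(u,Y)<Q^{2s}]\le2^{-s}.
\]
The next lemma is a form of the fact that uniform inputs have positive rate on every deletion channel, due to Jeong and Pernice \cite{JP}. We prove the tail bound that we need.

\begin{lemma}\label{lem:inf}
There is an integer $K=K(q)$ such that, for all $Q\ge2$, $s\ge1$ and $j\ge Ks$, a uniform $u\in\Sigma^j$ is $s$-informative with probability at least $1-Q^{-s}$.
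\end{lemma}
\begin{proof}
Let $\alpha=\min(p,q)$. Every trace $Y$ of $u$ has $P_u(Y)\ge\alpha^j$, and $|Y|\ge pj/2$ except with probability $e^{-pj/8}$. If $Q\ge\alpha^{-4/p}$, these give $Z(u,Y)\ge Q^{pj/4}$. So for large $K$ every $u$ is informative.

Now fix one of the finitely many smaller $Q$. Let $U$ be uniform in $\Sigma^d$, with trace $Y$. Given its length, $Y$ is uniform. Hence, in nats,
\[
\E\ln Z(U,Y)=I(U;Y)-H(|Y|)\ge\sum_{i=1}^dI(U_i;Y)-\ln(d+1).
\]
Choose $\chi:\Sigma\to\{-1,0,1\}$ with mean zero and $\E\chi^2\ge2/3$. Let $F_i$ be the sum of $\chi(Y_t)$ over those $t\le|Y|$ with $|t-1-p(i-1)|\le\sqrt d$. Then $\E F_i^2\le3\sqrt d$. By Chebyshev's inequality, position $i$ survives and lands in this range with probability at least $3p/4$. Thus $\E[\chi(U_i)F_i]\ge p/2$. The Pinsker and Cauchy--Schwarz inequalities give
\[
I(U_i;Y)\ge\tfrac12\E\big[\E[\chi(U_i)\mid Y]^2\big]\ge\frac{p^2}{24\sqrt d}.
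\]
We can therefore fix $d$ with $\E\ln Z(U,Y)>0$.

Split $u$ into blocks of length $d$ and a remainder. Since $Z(uu',yy')\ge Z(u,y)Z(u',y')$, the variable $\ln Z(u,Y)$ is at least $d\ln\alpha$ plus a sum of $\lfloor j/d\rfloor$ bounded i.i.d.\ variables of positive mean. By Hoeffding's inequality, $\Pr_{u,Y}[Z(u,Y)<Q^{2s}]\le(2Q)^{-s}$ when $K$ is large. Markov's inequality completes the proof.
\end{proof}

\subsection{Anchors}

An \emph{embedding} of $u\in\Sigma^j$ in $y$ is a map $\sigma:\{0,\dots,j\}\to\{0,\dots,|y|\}$ with steps in $\{0,1\}$, such that $u_t=y_{\sigma(t)}$ whenever $\sigma(t)=\sigma(t-1)+1$. In that case we say $u_t$ is \emph{matched} to $y_{\sigma(t)}$. An embedding with $a$ matches has \emph{weight} $(pQ)^aq^{j-a}$. The embeddings with endpoints $e,e'$ have total weight $Z(u,y(e,e'])$.

For $x\in\Sigma^n$ and an interval $I\subseteq[n]$, define
\begin{equation}\label{eq:A}
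A_I^-(x)=(n+1)q^{|I|}+\sum_{t\ge1}\sum_{\mathbf k,\mathbf i}(pQ)^tq^{|I|-t}\cdot p^tq^{i_t-i_1+1-t}\prod_{j=1}^t\one[x_{k_j}=x_{i_j}].
\end{equation}
The inner sum is over $k_1<\dots<k_t$ in $I$ and $i_1<\dots<i_t$ in $[n]$ with $i_j<k_j$ for all $j$. Define $A_I^+$ in the same way with $i_j>k_j$.

The factor $p^tq^{i_t-i_1+1-t}$ is the probability that positions $i_1,\dots,i_t$ become consecutive symbols of the trace. So $A^-_I$ bounds the expected weight of the embeddings of $x_I$ in a trace of $x$ that match each position to a symbol originating strictly to its left. Likewise $A_I^+$ bounds those that always match to the right.

\begin{lemma}\label{lem:A}
$A_I^-(x)$ does not depend on the symbols to the right of $I$. For uniform $x$, its expectation given the symbols to the left of $I$ is at most $n+1$. The mirror statements hold for $A_I^+$.
\end{lemma}
\begin{proof}
The first claim is clear. Revealing $x_I$ from left to right shows that the product in \eqref{eq:A} has conditional mean $Q^{-t}$. For each $t$, the sum of $p^tq^{i_t-i_1+1-t}$ over all $\mathbf i$ is at most $n$, since it is the expected number of length-$t$ substrings of the trace. Finally $\sum_t\binom{|I|}tp^tq^{|I|-t}=1$.
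\end{proof}

\begin{definition}
Let $\ell=Ks$. An interval $J$ of length $2\ell$ is an \emph{$s$-anchor} of $x$ if, for each prefix or suffix $I$ of $J$ with $|I|>\ell$, the string $x_I$ is $s$-informative and $A^\pm_I(x)\le Q^s$.

The \emph{cut rule} for $u\in\Sigma^{2\ell}$ takes a string $y$, samples an embedding $\sigma$ of $u$ in $y$ with probability proportional to its weight, and returns $\sigma(\ell)$.
\end{definition}

The rule is well defined because constant embeddings always exist. It depends on $u$ but not on the string that contains $u$.

\begin{lemma}[Cut lemma]\label{lem:cut}
Let $J=(i-\ell,i+\ell]$ be an $s$-anchor of $x$. Let $Y$ be a trace of $x$, and let $\pi(t)$ count the survivors among the first $t$ positions. Let $\hat\tau$ be the result of the cut rule for $x_J$ on the first $r\le\infty$ symbols of $Y$. Then
\[
\TV\big((Y,\hat\tau),(Y,\pi(i))\big)\le6\ell\,2^{-s}+\Pr[\pi(i+\ell)>r].
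\]
\end{lemma}
\begin{proof}
Let $\sigma$ be the sampled embedding, and let $\gamma(t)=\pi(i-\ell+t)$ be the true one. They \emph{meet} at $t$ if $\sigma(t)=\gamma(t)$. Let $E$ be the event that they meet at some $t\le\ell$ and at some $t\ge\ell$.

\textbf{Switching.} On $E$, exchange $\sigma$ and $\gamma$ between their first and last meetings. Both pieces embed the same part of $x$ onto the same part of $Y$. So the new deletion pattern yields the same trace, and has the same probability $p^{|Y|}q^{|x|-|Y|}$. The new $\sigma$ has the same endpoints and weight. The meeting times are unchanged. This is therefore a probability-preserving involution of $E$ that fixes $Y$ and exchanges $\hat\tau$ with $\pi(i)$. Hence the distance in the lemma is at most $\Pr[E^c]$.

\textbf{Meeting.} Fix a deletion pattern with $\pi(i+\ell)\le r$. If there is no meeting in $[0,\ell]$, then one of the events $E_j$, $\ell<j\le2\ell$, occurs. For $j<2\ell$, $E_j$ says that the first meeting is at $j$. The event $E_{2\ell}$ says that there is no meeting before $2\ell$.

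Let $I$ consist of the first $j$ positions of $J$. On $E_j$, the difference $\sigma-\gamma$ has constant sign before time $j$, because it changes by at most one per step. Suppose $\sigma$ makes a match at a step $t\le j$. If the sign is negative, then $\sigma(t)\le\gamma(t-1)$. If it is positive, then $\sigma(t)>\gamma(t)$. So the restriction of $\sigma$ to $I$ always matches to the left or always matches to the right. Let $X_I$ be the total weight of such embeddings of $x_I$ in $Y$. Then $\E X_I\le A_I^-+A_I^+\le2Q^s$.

Let $V>0$ be the total weight of the ways to continue an embedding from the value $\gamma(j)$ at time $j$, with $V=1$ if $j=2\ell$. Let $Z_I=Z(x_I,Y(\gamma(0),\gamma(j)])$. The embeddings in $E_j$ weigh at most $X_IV$, while all embeddings together weigh at least $Z_IV$. So $E_j$ has conditional probability at most $X_I/Z_I$. Since $Y(\gamma(0),\gamma(j)]$ is a trace of the informative string $x_I$,
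\[
\Pr[E_j,\ \pi(i+\ell)\le r]\le2^{-s}+Q^{-2s}\E X_I\le3\cdot2^{-s}.
\]
The event of no meeting in $[\ell,2\ell]$ is treated in the same way, using last meetings and suffixes of $J$. Summing over these $2\ell$ events proves the lemma.
\end{proof}

\section{Upper bound on traces for random strings}\label{sec:avg}

\subsection{Separating two windows}

\textbf{Parameters.} Let $M$ be a multiple of $128$ and let $b$ be an integer with
\begin{equation}\label{eq:b}
\max\{D(M),M^{C_1}\}\le2^b\le2^{\sqrt M}.
\end{equation}
Put
\[
r=\lfloor pM/2\rfloor,\qquad k=\lfloor\kappa b\rfloor,\qquad s=2b,\qquad\ell=Ks.
\]
The constant $\kappa\in(0,1)$ is fixed in the next proof. We then take $C_1$ large, and finally $M$ large, in terms of $q$ alone. For $w\in\Sigma^M$, let $\nu_w$ be the law of the first $r$ symbols of a trace of $w$ (the whole trace, if it is shorter).

\begin{lemma}\label{lem:deck}
Suppose $h^2(\nu_w,\nu_{w'})<2^{-b}/8$, and let $t\in\{M/32,M/8\}$. If $v\in\Sigma^k$ occurs as a substring of $w$ starting at a position at most $t$, then it occurs in $w'$ starting at a position at most $2t$.
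\end{lemma}
\begin{proof}
Let $\tau=3pt/2$ and $\omega(i)=\Pr[1+\Bin(i-1,p)\le\tau]$. Define
\begin{align*}
F_y(\zeta)&=\sum_{j_1<\dots<j_k,\ j_1\le\tau}\one[y_{j_1}\cdots y_{j_k}=v]\,\zeta^{j_k-j_1-k+1},\\
f_w(z)&=\sum_{i_1<\dots<i_k}\one[w_{i_1}\cdots w_{i_k}=v]\,\omega(i_1)\,z^{i_k-i_1-k+1}.
\end{align*}
Summing over the origins of the $k$ trace symbols gives
\[
\E_{Y\sim P_w}F_Y(\zeta)=p^kf_w(q+p\zeta).
\]
For a fixed first index and $0\le\rho<1$, the sum of $\rho^{j_k-j_1-k+1}$ over all tuples is at most $(1-\rho)^{-(k-1)}$.

Let $|\zeta|\le1/4$ and $|y|\le M$. The terms of $F_y(\zeta)$ have total absolute value at most $M2^k$. Those with $j_k>r$ have exponent at least $pM/4$, so they total at most $M2^k2^{-pM/4}$. The other terms depend only on the first $r$ symbols of $y$. Both $\TV(\nu_w,\nu_{w'})$ and $2^{-pM/4}$ are at most $\frac12 2^{-b/2}$. Therefore the polynomial
\[
G=\frac{f_w-f_{w'}}{2M(2/p)^k}
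\]
satisfies $|G|\le2^{-b/2}$ on the disc $|z-q|\le p/4$. It also satisfies $|G|\le1$ on the larger disc $|z|\le1-p/2$, whose interior contains the first. By the two-constants theorem, $|G(0)|\le2^{-\theta b/2}$ for some $\theta=\theta(q)\in(0,1]$. Choose $\kappa=\theta/(4\log(2/p))$. Then, for large $C_1$,
\[
|f_w(0)-f_{w'}(0)|\le2M2^{-\theta b/4}<1/4.
\]

Now $f_w(0)$ is the sum of $\omega(i)$ over the starting positions of $v$ in $w$. By the Chernoff bound, $\omega(i)\ge1/2$ for $i\le t$, and $\omega(i)\le1/(4M)$ for $i>2t$. If the conclusion failed, we would have $f_w(0)\ge1/2$ and $f_{w'}(0)\le1/4$.
\end{proof}

\begin{definition}
For $0\le i\le M-2\ell$, let $J_i=(i,i+2\ell]$. Position $i$ is \emph{flawed} in $w\in\Sigma^M$ if $J_i$ is not an $s$-anchor of $w$, or if some substring of length $k-1$ inside $J_i$ also occurs at another position of $w$. The string $w$ is \emph{regular} if it has fewer than $M/200$ flawed positions.
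\end{definition}

\begin{lemma}\label{lem:reg}
A uniform $w\in\Sigma^M$ is regular except with probability $2Q^{-c_1M}$, where $c_1=c_1(q)>0$.
\end{lemma}
\begin{proof}
Call a flaw at $i$ a \emph{left} flaw if it is caused by an uninformative $w_I$, by $A^-_I>Q^s$, or by an earlier occurrence of a substring. Call it a \emph{right} flaw if it is caused by $A_I^+>Q^s$ or by a later occurrence.

A left flaw at $i$ is determined by $w(0,i+2\ell]$. By Lemmas~\ref{lem:inf} and~\ref{lem:A}, its probability given $w(0,i]$ is at most
\[
2\ell(M+2)Q^{-s}+2\ell MQ^{-(k-1)}\le Q^{-k/2}.
\]
Here we used $s\ge k\ge\kappa C_1\log M-1$. So any $g$ positions with disjoint intervals $J_i$ all have left flaws with probability at most $Q^{-gk/2}$. The same holds for right flaws, by revealing $w$ in reverse.

An irregular string has at least $M/400$ positions with flaws of the same kind. Among these we can greedily choose $g=\lceil M/(800\ell)\rceil$ with disjoint intervals. This has probability at most $2M^gQ^{-gk/2}\le2Q^{-gk/4}$. Since $k/\ell\ge\kappa/(4K)$, the lemma follows.
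\end{proof}

\begin{proposition}\label{prop:sep}
If regular strings $w,w'$ differ in their first $M/64$ symbols, then $h^2(\nu_w,\nu_{w'})\ge2^{-b}/8$.
\end{proposition}
\begin{proof}
Suppose not. Since $\ell=O(\sqrt M)$, at least $M/200$ positions $i\in[M/64,\,M/32-2\ell]$ are unflawed in $w$. Fix one, and let $u=w_{J_i}$. By Lemma~\ref{lem:deck}, the first $k$ symbols of $u$ equal $w'(i',i'+k]$ for some $i'<M/16$.

We claim that $w'_{J_{i'}}=u$. Suppose the first $j$ symbols agree, where $k\le j<2\ell$. The length-$k$ substring of $w'$ ending at $i'+j+1$ starts before $M/8$. By Lemma~\ref{lem:deck} with the roles reversed, it occurs in $w$. Its first $k-1$ symbols occur in $w$ only once, ending at $i+j$. Hence $w'_{i'+j+1}=w_{i+j+1}$, and the claim follows by induction.

Distinct unflawed positions $i$ give distinct strings $u$, and so distinct positions $i'$. Because $w'$ is regular, we can choose $i$ so that $i'$ is unflawed in $w'$. Then the same string $u$ occupies an $s$-anchor of each of $w$ and $w'$.

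Consider the randomized map that applies the cut rule for $u$ and keeps the symbols up to the cut. Put $a=w(0,i+\ell]$ and $a'=w'(0,i'+\ell]$. By Lemma~\ref{lem:cut}, this map sends $\nu_w$ and $\nu_{w'}$ to within total variation
\[
6\ell2^{-2b}+\Pr[\Bin(M/8,p)>r]\le2^{-b}/100
\]
of $P_a$ and $P_{a'}$, respectively. By the triangle inequality,
\[
h(P_a,P_{a'})\le\big(8^{-1/2}+2/10\big)2^{-b/2}<2^{-b/2}.
\]
But $a\ne a'$: either their lengths differ, or both extend past position $M/64$. This contradicts Lemma~\ref{lem:wc}(b) and \eqref{eq:b}.
\end{proof}

\subsection{The decoder}

\textbf{Parameters.} Fix $A\ge1$. Let $N$ be large and $2\le Q\le N$. For a large constant $C_2=C_2(q,A)$, put
\[
S=\lceil C_2\log N/\log Q\rceil,\qquad\Lambda=KS,\qquad M=128\Lambda .
\]
Then $M$ is large and $Q^M=N^{O(1)}$. Choose $b$ so that $2^b$ is between $1$ and $4$ times $\max\{D(M),M^{C_1}\}$. Theorem~\ref{thm:known}(a) gives \eqref{eq:b}, and Theorem~\ref{thm:known}(c) gives $2^b=O(D(M))$.

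For $x\in\Sigma^N$, define
\begin{align*}
\Phi(x)={}&\#\{i:\ x(i,i+M]\text{ is not regular}\}\\
&+\sum_{\Lambda<|I|\le2\Lambda}\Big(\one[x_I\text{ is not $S$-informative}]+Q^{-S}\big(A_I^-(x)+A_I^+(x)\big)\Big),
\end{align*}
where $I$ ranges over intervals of $[N]$. If $\Phi(x)<1$, then every window of length $M$ is regular and every interval of length $2\Lambda$ is an $S$-anchor of $x$.

\begin{proposition}\label{prop:dec}
With constants depending on $q$ and $A$, the following hold.
\begin{enumerate}
\item[(a)] For uniform $x$, $\E\Phi(x)\le N^{-A}/2$.
\item[(b)] A deterministic polynomial time decoder recovers every $x$ with $\Phi(x)<1$, with error at most $N^{-A}/2$, from $T=O(D(M)\log N)$ traces. Moreover $T\le N$.
\item[(c)] The sum of $\Phi$ over any product set $\Omega_1\times\dots\times\Omega_N\subseteq\Sigma^N$ can be computed in polynomial time.
\end{enumerate}
\end{proposition}
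\begin{proof}
(a) By Lemmas~\ref{lem:inf}, \ref{lem:A} and~\ref{lem:reg},
\[
\E\Phi\le2NQ^{-c_1M}+N^2(2N+3)Q^{-S}.
\]
This is at most $N^{-A}/2$ for large $C_2$.

(b) \textbf{Algorithm.} The decoder works in rounds $i=0,\Lambda,2\Lambda,\dots$, using the same $T$ traces each time. At the start of a round $i>0$ it knows $x(0,i+\Lambda]$.
\begin{enumerate}
\item Apply the cut rule for $x(i-\Lambda,i+\Lambda]$ to each whole trace, and keep the symbols after the cut. In round $0$, keep the whole trace.
\item If $N-i>M$, truncate each result to $r$ symbols. The candidates are the regular strings $w\in\Sigma^M$, with laws $\nu_w$. Two candidates are \emph{rivals} if they differ in their first $M/64=2\Lambda$ symbols.

If $N-i\le M$, the round is the last one. The candidates are all $w\in\Sigma^{N-i}$, with laws $P_w$, and any two are rivals.
\item For rivals $w,w'$, take $\psi$ from Lemma~\ref{lem:test}. The \emph{score} of a trace is the expectation of $\psi$ over the randomness of the cut. Say that $w$ \emph{beats} $w'$ if the $T$ scores have positive sum.
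\item Find a candidate that beats all its rivals. Take its first $2\Lambda$ symbols as $x(i,i+2\Lambda]$. In the last round, take all of it.
\end{enumerate}
Since the scores average over the cut, the algorithm is deterministic.

\textbf{Analysis.} Consider round $i$ run with the true anchor, and let $w$ be the true candidate. By Lemma~\ref{lem:cut}, step 1 gives a law within $6\Lambda2^{-S}$ of $P_{x(i,N]}$. The first $r$ symbols of such a trace come from $w$, except with probability $e^{-pM/8}$. As $S=\Omega(M)$ and $b\le\sqrt M$, each processed trace is within total variation $2^{-b}/32$ of the law of the candidate $w$.

Rivals have $h^2\ge2^{-b}/8$, by Proposition~\ref{prop:sep} or, in the last round, by Lemma~\ref{lem:wc}(b). Lemma~\ref{lem:test} and Jensen's inequality give $\E e^{-\mathrm{score}/9}\le\exp(-2^{-b}/288)$. So $w$ fails to beat a given rival with probability at most $\exp(-T2^{-b}/288)$.

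If $w$ beats all its rivals, then no rival of $w$ can be selected, because the scores are antisymmetric. The round is then correct. A union bound over rounds and rivals, followed by induction on the rounds, bounds the error by
\[
NQ^M\exp(-T2^{-b}/288).
\]
This is at most $N^{-A}/2$ for some $T=O(2^b\log N)$. Since $b=O(\sqrt{\log N})$, we have $T\le N$.

\textbf{Run time.} The candidate laws, regularity and informativeness can be computed exactly by enumeration in time $Q^{O(M)}=N^{O(1)}$. So can $D(M)$ up to a factor $2$, using the rational quantity $\Delta$ from Lemma~\ref{lem:test}. This suffices to choose $b$. The law of a cut is found by dynamic programming over the pairs $(t,\sigma(t))$.

(c) Each indicator in $\Phi$ depends on at most $M$ symbols and is handled by enumeration. To average \eqref{eq:A}, enumerate $x_I$ and $\mathbf k$, which have polynomially many values. Each factor $\one[x_{k_j}=x_{i_j}]$ is then either determined or depends on its own independent coordinate outside $I$. Replace it by its mean, and sum over $\mathbf i$ by dynamic programming over the pairs $(j,i_j)$.
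\end{proof}

Parts (a) and (b), with Markov's inequality, prove the upper bound in Theorem~\ref{thm:avg}.

\section{Upper bound on traces for codes}\label{sec:codes}

In this section we prove Theorem~\ref{thm:ub}, taking $\eps$ sufficiently small.

\subsection{Short codes}

\begin{lemma}\label{lem:enum}
Let $\Omega\subseteq\Sigma^N$ be a product set, and let $\Psi\ge0$ have mean at most $1/2$ on $\Omega$. Suppose the sum of $\Psi$ over the strings in $\Omega$ with any given prefix can be computed in polynomial time. Then there is an injection from $\{1,\dots,\lceil|\Omega|/2\rceil\}$ into $\{x\in\Omega:\Psi(x)<1\}$ that can be computed and inverted in polynomial time.
\end{lemma}
\begin{proof}
Give a prefix $v$ the capacity
\[
\mathrm{cap}(v)=\max\Big\{0,\Big\lceil\sum_{x\in\Omega\text{ extending }v}(1-\Psi(x))\Big\rceil\Big\}.
\]
Then $\mathrm{cap}(v)\le\sum_{a\in\Sigma}\mathrm{cap}(va)$, and the empty prefix has capacity at least $|\Omega|/2$. A full string in $\Omega$ has capacity $1$ if $\Psi(x)<1$, and $0$ otherwise.

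Pass an index $t\le\mathrm{cap}(v)$ to the first child $va$ with $\sum_{a'\le a}\mathrm{cap}(va')\ge t$, and subtract $\sum_{a'<a}\mathrm{cap}(va')$ from it. Repeating this reaches a string of capacity $1$ with index $1$. Adding back the subtracted amounts inverts the map.
\end{proof}

Suppose $1/\eps\le n\le\eps^{-13}$. Apply Proposition~\ref{prop:dec} with $N=n$ and $A=2$, and Lemma~\ref{lem:enum} with $\Omega=\Sigma^n$ and $\Psi=\Phi$. The code has at least $Q^{n-1}$ words, so its rate is at least $1-\eps$. Its error is at most $n^{-2}/2\le\eps2^{-\eps^{13}n}$. Since $\log n\le13L$, this proves Theorem~\ref{thm:ub} in this range.

\subsection{Construction of long codes}

Now let $n>\eps^{-13}$. We use a simplified form of the concatenation in \cite{BLS}, which encodes the synchronization symbols separately from the content.

\textbf{Inner code.} Let $N=\lceil\eps^{-2}\rceil$ and $m=16\lceil C_3\log N\rceil$, for a large constant $C_3$. Then fix a constant $A\ge5$ with $4^mN^{-A}\le1/4$, and take $\Phi$ and $T$ from Proposition~\ref{prop:dec}. Note that $T\le CL\cdot D(CL/\log Q)$.

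Let $\Omega$ consist of the strings in $\Sigma^N$ whose first $m$ and last $m$ symbols are nonzero. Then $|\Omega|\ge4^{-m}Q^N$. Let $\Psi$ be $\Phi$ plus the number of windows of length $m/4$ with fewer than $m/16$ nonzero symbols. Its mean on $\Omega$ is at most $4^mN^{-A}+Ne^{-m/32}\le1/2$. The added terms have binomial tails as their conditional means, so Lemma~\ref{lem:enum} applies. It gives an inner code with $2^g$ words, where $g\ge N\log Q-2m-2$. This code is decodable from $T$ traces with error at most $N^{-5}$.

\textbf{Encoding.} Let $R$ be as in Theorem~\ref{thm:sync}, and put $N'=N+(R+2)m\le2N$ and $n_1=\lfloor n/N'\rfloor$. Let $z\in[R]^{n_1}$ be the synchronization string. Encode the message with the outer code of Lemma~\ref{lem:outer}. Map its symbols to inner codewords $a_1,\dots,a_{n_1}$. The codeword consists of $n-n_1N'$ zeros followed by the \emph{frames}
\[
0^m\;1^{z_im}\;0^{(R+1-z_i)m}\;a_i,\qquad i=1,\dots,n_1.
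\]
The rate is at least $(1-\eps/2)(1-O(m/N))(1-N'/n)\ge1-\eps$.

\textbf{Decoding.}
\begin{enumerate}
\item In each trace, remove every maximal run of at least $pm/2$ zeros. This splits the trace into \emph{pieces}. Call a piece \emph{long} if it has more than $(R+1)m$ symbols, and \emph{short} otherwise.
\item Each long piece immediately preceded by a short piece is an \emph{item}. Its label is the element of $[R]$ nearest to the length of that short piece divided by $pm$.
\item Run the algorithm of Theorem~\ref{thm:sync} on the labels. If exactly one item receives index $i$, use it as the trace of $a_i$. Otherwise use the empty string.
\item Run the inner decoder for each $i$, and then the outer decoder.
\end{enumerate}
All steps take time polynomial in $n$.

\subsection{Analysis}

Call frame $i$ \emph{intact} in a trace if all of the following hold.
\begin{enumerate}
\item Each of the two displayed runs of zeros keeps at least $pm/2$ symbols.
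\item The number of survivors of $1^{z_im}$ differs from $pz_im$ by less than $pm/2$.
\item The trace of $a_i$ has more than $(R+1)m$ symbols, and includes one of the first $m$ and one of the last $m$ symbols of $a_i$.
\item The trace of $a_i$ has no run of $pm/2$ or more zeros.
\end{enumerate}
Conditions 1--3 fail with probability $e^{-\Omega(m)}$, by the Chernoff bound. If condition 4 fails, then some window of $a_i$ of length $m/4$ either keeps at least $pm/2$ symbols or loses all of its at least $m/16$ nonzero symbols. This has probability $Ne^{-\Omega(m)}$. So for large $C_3$, each frame is intact except with probability $N^{-5}$, independently of the others.

Assign each item to the frame in which its first symbol originates. If frame $i$ and the next frame (if any) are intact, exactly two pieces begin in frame $i$. They are the traces of $1^{z_im}$ and of $a_i$. The frame therefore gives exactly one item, equal to the trace of $a_i$ and labeled $z_i$. Any other frame gives at most $2N$ items. Hence, if $e$ frames are not intact, the label sequence arises from $z$ by at most $6Ne$ insertions and deletions, with the correct items as the non-inserted symbols.

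By the Chernoff bound, the following hold except with probability $(T+1)\exp(-n_1N^{-5}/3)$:
\begin{itemize}
\item every trace has $e\le2n_1N^{-5}$;
\item the inner decoder, given the true traces of the $a_i$, fails for at most $2n_1N^{-5}$ indices.
\end{itemize}
Assume both, and put $d=12n_1N^{-4}$. In one trace, each insertion or deletion spoils at most one index in step 3, and each wrongly indexed item spoils at most two. So at most $7d$ indices are spoiled per trace. Since $T\le N$, the outer decoder sees at most
\[
7dT+2n_1N^{-5}\le86\,n_1N^{-3}\le\eps^4n_1
\]
errors, and it corrects them. Finally $n_1N^{-5}=\Omega(\eps^{12}n)$ and $\eps^{13}n>1$, so the failure probability is at most $\eps2^{-\eps^{13}n}$. This proves Theorem~\ref{thm:ub}.\qed

\section{Lower bound on traces}\label{sec:lb}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $m=\lceil L/(8\log Q)\rceil$. Take $c\le1/8$ so small that $q^{cL/p}\ge\eps^{1/8}$. Then $T\le cLD(m)$. We claim that
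\begin{equation}\label{eq:max}
\sum_y\max_{a\in\Sigma^m}P_a^{\otimes T}(y)\le Q^m\big(1-\tfrac12\sqrt\eps\big).
\end{equation}
If $m=1$, the left side equals $Q-(Q-1)q^T$, and $q^T\ge q^{cL/p}\ge\eps^{1/8}$. If $m\ge2$, then $Q^m\le\eps^{-1/4}$. By Lemma~\ref{lem:wc}(c), two of the $Q^m$ laws overlap in mass at least $\frac12\eps^{1/4}$. The left side is then at most $Q^m-\frac12\eps^{1/4}$. In both cases \eqref{eq:max} follows.

Split the codeword into $\lfloor n/m\rfloor$ blocks of length $m$ and a remainder. Give the decoder the $T$ traces of each part separately, which can only help it. Write $\mathcal W$ for the resulting product channel. The success probability on a uniform codeword is at most
\[
\frac1{|\mathcal C|}\sum_y\max_{x\in\Sigma^n}\mathcal W(y\mid x)\le Q^{\eps n}\big(1-\tfrac12\sqrt\eps\big)^{\lfloor n/m\rfloor}\le\exp\Big(\eps Ln-\frac{\sqrt\eps\,n}{4L}\Big).
\]
We used that the sum factors over the parts, that $\ln Q\le L$, and that $m\le L\le n$. For small $\eps$ the last expression is at most $\exp(-\eps^{2/3}n)$.
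\end{proof}

Taking $\eps=1/n$ and $\mathcal C=\Sigma^n$ gives the lower bound in Theorem~\ref{thm:avg}.

\section{Conclusion and open problems}

At a fixed deletion probability, coded and average-case trace reconstruction both amount to the worst-case problem on logarithmically short strings. Three questions remain.
\begin{enumerate}
\item What is the order of $\log D(m)$? It lies between $\log m\log\log m$ and $\log^{3+o(1)}m$. By our theorems, improving the exponent or the order of either bound improves the corresponding bound for codes, and conversely.
\item Is $\log D(2m)=(1+o(1))\log D(m)$? If so, the optimal number of traces for binary codes is $D(L)^{1+o(1)}$.
\item Does the reduction extend to channels with insertions and substitutions, as Rubinstein's does?
\end{enumerate}

\appendix
\section{Omitted details}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:outer}]
Fields of characteristic two can be constructed in deterministic polynomial time \cite{Shoup}. If $n_1\le2^g$, use a Reed--Solomon code over $\mathbb F_{2^g}$ of dimension $\lceil(1-\eps/2)n_1\rceil$.

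Otherwise $\lambda=\lceil\log n_1\rceil$ exceeds $\eps^{-2}/2$. The greedy Gilbert--Varshamov construction gives a binary code with $2^\lambda$ words, length $\lambda'=\lceil(1+\eps/8)\lambda\rceil$ and distance at least $\eps^2\lambda'$. Exhaustive search builds and decodes it in time $2^{O(\lambda)}=\mathrm{poly}(n_1)$. Concatenate it with an outer Reed--Solomon code over $\mathbb F_{2^\lambda}$ of length $n_2=\lfloor n_1/\lambda'\rfloor$ and dimension $\lceil(1-\eps/8)n_2\rceil$, and pad to length $n_1$.

The result is a binary code of rate at least $1-\eps/2$. Decoding the inner blocks and then the outer code corrects $\Omega(\eps^3n_1)\ge\eps^4n_1$ errors. Use this code separately on each of the $g$ bit positions of the symbols.
\end{proof}

\end{document}
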